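\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\Fpbar}{\overline{\mathbf F}_p}
\newcommand{\Qpbar}{\overline{\mathbf Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gP}{\mathfrak P}
\newcommand{\gQ}{\mathfrak Q}
\newcommand{\gS}{\mathfrak S}
\newcommand{\Mbar}{\overline{\mathfrak M}}
\newcommand{\rbar}{\overline r}
\newcommand{\ebar}{\overline\varepsilon}
\newcommand{\ul}{\underline\lambda}
\newcommand{\red}{\mathrm{red}}
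\newcommand{\St}{\mathrm{St}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Wt}{Wt}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\Coc}{Coc}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Breuil--M\'ezard cycles in arbitrary dimension]{The Breuil--M\'ezard cycles of Serre weights for Galois representations of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/\Qp$ be finite, with no restriction on $p$ or on the ramification. Consider the special fibre of the stack of $d$-dimensional crystalline representations of $G_K$ whose Hodge type lifts a Serre weight $\sigma$. We show that it contains the component labelled by $\sigma$ with multiplicity one, and that its other components have strictly smaller labels. When $\sigma$ lies in the closure of the lowest alcove we determine its cycle completely. For $d=2$ this gives a local proof, valid also for $p=2$, of the geometric form of the weight part of Serre's conjecture due to Caraiani, Emerton, Gee and Savitt.
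\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite extension $K/\Qp$ with residue field $k$, and an integer $d\ge2$. Emerton and Gee \cite{EG} attach to these data a formal algebraic stack $\cX_d$ whose $\Fpbar$-points are the representations $\rbar:G_K\to\GL_d(\Fpbar)$. Its reduced substack $\cX_{d,\red}$ has one irreducible component $\cX^\sigma_{d,\red}$ for each Serre weight $\sigma$, that is, for each irreducible $\Fpbar$-representation of $\GL_d(k)$.

For a Hodge type $\ul$, the special fibre of the stack of crystalline representations of type $\ul$ defines an effective cycle $Z(\ul)$ in the free abelian group on these components. Let $W(\rbar)$ be the set of $\sigma$ such that $\rbar$ has a crystalline lift of some Hodge type lifting $\sigma$. Caraiani, Emerton, Gee and Savitt \cite{CEGS} raise, for every $d$, the problem of describing the weights of $\rbar$ through the components on which it lies. They solve it as follows in dimension two.

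\begin{thm}[{\cite[Thm.~1.2]{CEGS}}]\label{thm:CEGS}
Let $d=2$ and $p>2$. The cycle attached to $\sigma$ by the potentially Barsotti--Tate case of the Breuil--M\'ezard conjecture is $\cX^\sigma_{2,\red}$, unless $\sigma=\chi\otimes\St$ is Steinberg, when it is $\cX^{\chi\otimes\St}_{2,\red}+\cX^\chi_{2,\red}$. Its support consists of the $\rbar$ with $\sigma\in W(\rbar)$.
\end{thm}

We compute the cycles of Serre weights without assuming $d=2$ or $p>2$. Write $\sigma=F(\lambda)$, where $\lambda=(\lambda_i)$ is a tuple of restricted highest weights indexed by the embeddings of $k$. (Section~\ref{sec:notation} has the precise conventions.) Call $\sigma$ \emph{small} if
\begin{itemize}
\item $\lambda_{i,1}-\lambda_{i,d}\le p-1$ for all $i$, with strict inequality for some $i$, and
\item each $\lambda_i$ is minimal among the dominant weights linked to it.
\end{itemize}
Characters are small for all $p$ and $d$. So is every weight in the closure of the lowest alcove, given by $\lambda_{i,1}-\lambda_{i,d}\le p-d+1$, apart from the Steinberg weights when $d=2$. In particular every Serre weight of $\GL_2(k)$ is small or Steinberg.

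\begin{thm}\label{thm:small}
Let $p$, $K$ and $d$ be arbitrary, and let $\ul$ be any Hodge type lifting $\sigma$.
\begin{enumerate}
\item If $\sigma$ is small, then $Z(\ul)=\cX^\sigma_{d,\red}$.
\item If $d=2$ and $\sigma=\chi\otimes\St$, then $Z(\ul)=\cX^{\chi\otimes\St}_{2,\red}+\cX^\chi_{2,\red}$.
\end{enumerate}
In both cases $\sigma\in W(\rbar)$ if and only if $\rbar$ lies in the support of this cycle, and the special fibre of the crystalline lifting ring $R^{\ul}_{\rbar}$ is generically reduced for every $\rbar$.
\end{thm}

For an arbitrary weight we determine the leading term. The \emph{height} of $\sigma=F(\lambda)$ is $\|\sigma\|=\sum_i\sum_{j<l}(\lambda_{i,j}-\lambda_{i,l})$.

\begin{thm}\label{thm:triangular}
Let $p$, $K$, $d$ and $\sigma$ be arbitrary, and let $\ul$ lift $\sigma$. Then
\[
Z(\ul)=\cX^\sigma_{d,\red}+\sum_{\|\sigma'\|<\|\sigma\|}n_{\sigma'}\,\cX^{\sigma'}_{d,\red},\qquad n_{\sigma'}\in\Z_{\ge0}.
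\]
\end{thm}

Thus the labelling of the components can be read off from $p$-adic Hodge theory: for $\rbar$ in a dense open subset of $\cX^\sigma_{d,\red}$, the weight $\sigma$ is the unique element of least height in $W(\rbar)$. Theorem~\ref{thm:support} restricts the $\sigma'$ further, and applies to all regular Hodge types.

The geometric Breuil--M\'ezard conjecture \cite[\S8.2]{EG} predicts that there are cycles $Z^\sigma$ with
\begin{equation}\label{eq:BM}
Z(\ul)=\sum_\sigma[\overline V_{\ul}:\sigma]\,Z^\sigma,
\end{equation}
where $\overline V_{\ul}$ is the reduction of the algebraic representation of $\GL_d(\cO_K)$ of highest weight $\ul$. Choose one lift of each Serre weight. The corresponding equations \eqref{eq:BM} have a unique solution $(Z^\sigma)$, which is therefore the only candidate for the cycles of the conjecture.

\begin{cor}\label{cor:basis}
Each $Z^\sigma-\cX^\sigma_{d,\red}$ is an integral combination of components of height less than $\|\sigma\|$, and it vanishes if $\sigma$ is small. The map $\sigma\mapsto Z^\sigma$ is an isomorphism from the Grothendieck group of $\Fpbar[\GL_d(k)]$ onto the free abelian group on the irreducible components of $\cX_{d,\red}$.
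\end{cor}

We do not determine the coefficients $n_{\sigma'}$ outside the range of Theorem~\ref{thm:small}. Nor do we prove that every $Z^\sigma$ is effective, or that the remaining equations of the conjecture hold.

Let us compare these results with earlier ones. The proof of Theorem~\ref{thm:CEGS} rests on \cite{GK,GLS}, and hence on Taylor--Wiles patching; Wang \cite{Wang} extended the weight elimination of \cite{GLS} to $p=2$. The closest result in higher dimension is that of Boxer, Calegari, Gee, Newton and Thorne \cite[\S2]{BCGNT}, who prove generic reducedness for $\ul=0$ when $p>d$. We take from them the idea of showing that a suitable point has only ordinary lifts. For $K$ unramified and sufficiently generic weights, Breuil--M\'ezard cycles are constructed by Le, Le Hung, Levin and Morra \cite{LLLM} and by Feng and Le Hung \cite{FLH}, and triangularity is known in that setting. Bartlett \cite{Bar} treats ramified fields when the Hodge--Tate weights are small relative to $p$. Bartlett, Le Hung and Levin \cite{BLL} prove the conjecture for $d=3$, $p\ge5$ and Hodge type $0$. Bhatt, Gee and Kisin \cite{BGK} constrain the reductions of crystalline representations by a different use of prismatic structures.

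Our argument is local. A crystalline lift of $\rbar$ gives a lattice in the \'etale $\varphi$-module of $\rbar$. Modulo $u$ this lattice carries a Hodge flag and a Sen operator \cite{BL,MW,GL}. We consider ordinary lattices for which \emph{every} subspace stable under the Sen operator is transverse to the Hodge flag; the model for this condition is the notion of an oper. In Section~\ref{sec:transverse} we show that one such lattice bounds the Hodge type of every crystalline lift of $\rbar$ from below. In Section~\ref{sec:existence} we construct a point with such a lattice on each component of $\cX_{d,\red}$. The theorems are deduced in Section~\ref{sec:cycles}. Sections~\ref{sec:ordinary} and~\ref{sec:BK} are preparatory, and the appendix contains some linear algebra.

\section{Notation and conventions}\label{sec:notation}

\subsubsection*{Galois theory}
Let $e$ and $f$ be the ramification index and residue degree of $K$. Fix a uniformiser $\pi$, with Eisenstein polynomial $E(u)$. Our coefficient ring $\cO$ is the ring of integers of a large finite extension of $\Qp$, with uniformiser $\varpi$ and residue field $\F$; we enlarge it whenever convenient. Index the embeddings $\iota_i:k\to\F$ by $i\in\Z/f\Z$, with $\iota_{i+1}^p=\iota_i$, and let $\omega_i$ be the corresponding fundamental characters. The cyclotomic character is $\varepsilon$, so $\ebar|_{I_K}=\prod_i\omega_i^e$. We write $\kappa\mid i$ if $\kappa:K\to\Qpbar$ induces $\iota_i$. A class in $H^1(G_K,\ebar)$ is \emph{tr\`es ramifi\'ee} if it pairs nontrivially with the unramified line in $H^1(G_K,\F)$.

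\subsubsection*{Weights}
An element of $\Z^d$ is \emph{dominant} if its entries are nonincreasing, and \emph{central} if they are equal. We write $\le$ for the dominance order, which includes equality of the sums of the entries. Put
\[
\eta=(0,-1,\dots,1-d),\qquad \|\nu\|=\sum_{j<l}(\nu_j-\nu_l),\qquad \wid(\nu)=\nu_1-\nu_d .
\]
Both functions are linear and increasing for $\le$, the first strictly so. For dominant $\xi$, let $\Wt(\xi)$ be the set of elements whose dominant rearrangement is $\le\xi$. Write $\nu\sim\nu'$ if $\nu$ is congruent modulo $p$ to a permutation of $\nu'$. Two weights $\nu,\nu'$ with the same sum are \emph{linked} if $\nu+\eta\sim\nu'+\eta$. Distinct dominant weights with $\wid\le p-d+1$ are never linked, because a closed alcove is a fundamental domain for the affine Weyl group.

A tuple $\nu=(\nu_i)_{i\in\Z/f\Z}$ of weights is \emph{restricted} if $0\le\nu_{i,j}-\nu_{i,j+1}\le p-1$ for all $i,j$. It then defines a Serre weight $F(\nu)$. We have $F(\nu)\cong F(\nu')$ if and only if $\nu_i'-\nu_i=pz_{i-1}-z_i$ for some central $z_i$. We call $j$ a \emph{Steinberg index} of $\nu$ if $\nu_{i,j}-\nu_{i,j+1}=p-1$ for all $i$.

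\subsubsection*{$p$-adic Hodge theory}
We use the normalisations of \cite{CEGS}, also for the labels of components. Thus $\varepsilon$ has Hodge--Tate weight $-1$. A \emph{Hodge type} is a tuple $\ul=(\lambda_\kappa)$ of dominant weights. A representation has this type if its $\kappa$-labelled Hodge--Tate weights are the entries of $-(\lambda_\kappa+\eta)$. It is \emph{ordinary} if it has a full flag whose $j$th graded piece is crystalline with weights $-(\lambda_\kappa+\eta)_j$. Put $\lambda_i=\sum_{\kappa\mid i}\lambda_\kappa$. We say that $\ul$ is \emph{concentrated} if for each $i$ at most one $\lambda_\kappa$ with $\kappa\mid i$ is nonzero. It \emph{lifts} $\sigma$ if moreover $\lambda=(\lambda_i)$ is restricted and $F(\lambda)=\sigma$.

\subsubsection*{Stacks}
By \cite[\S4.8]{EG}, the special fibre of the crystalline stack of type $\ul$ is an algebraic stack of finite type, supported on a union of components of $\cX_{d,\red}$. Its cycle is $Z(\ul)$. Its points are the $\rbar$ with a crystalline lift of type $\ul$. It has versal rings $R^{\ul}_{\rbar}/\varpi$, where $R^{\ul}_{\rbar}$ is the reduced $\cO$-flat quotient of the universal lifting ring whose $\Qpbar$-points are these lifts.

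\subsubsection*{Lattices}
Let $L,L'$ be $\F[[u]]$-lattices in a $d$-dimensional $\F((u))$-vector space. There is a unique dominant $a=\inv(L,L')$ such that $L$ has a basis $(b_j)$ for which $(u^{a_j}b_j)$ is a basis of $L'$. We use two standard facts. First, $\inv(L,L'')\le\inv(L,L')+\inv(L',L'')$. Second, for any full flag of the vector space, $\gr_jL'=u^{m_j}\gr_jL$ with $m\in\Wt(\inv(L,L'))$.

Put $\overline L=L/uL\otimes\Fpbar$. If the $a_j$ are distinct, the subspaces $H^j=\langle\overline b_j,\dots,\overline b_d\rangle$ of $\overline L$ do not depend on the basis. We call $H^\bullet$ the flag \emph{defined by $L'$}. An endomorphism of $\overline L$ is \emph{transverse to $H^\bullet$} if $W\cap H^{j+1}=0$ for every $j$ and every stable subspace $W$ of dimension $j$.

\section{Ordinary deformation rings}\label{sec:ordinary}

\begin{defn}
Let $\nu$ be restricted. A representation $\rbar$ is \emph{nondegenerate of weight $\nu$} if it has a stable full flag $\Fil_\bullet$, with graded pieces $\chi_1,\dots,\chi_d$, such that:
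\begin{itemize}
\item $\chi_j|_{I_K}=\ebar^{1-j}\prod_i\omega_i^{\nu_{i,j}}$, and each $\Fil_{j+1}/\Fil_{j-1}$ is nonsplit;
\item if $j$ is a Steinberg index, then $\chi_j/\chi_{j+1}=\ebar$ and this extension is tr\`es ramifi\'ee; otherwise $\chi_j/\chi_{j+1}\ne1,\ebar$.
\end{itemize}
\end{defn}

The $\Fil_j$ are then the only subrepresentations of $\rbar$. By Tate duality,
\begin{equation}\label{eq:H2}
\dim H^2(G_K,\Hom(\chi_{j+1},\Fil_j))=\begin{cases}1&\text{if $j$ is a Steinberg index,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lem}\label{lem:dense}
The nondegenerate representations of weight $\nu$ all lie on $\cX^{F(\nu)}_{d,\red}$, and are dense in it.
\end{lem}

\begin{proof}
A dense set of points of this component is nondegenerate of weight $\nu$, by its description in \cite[Thms.~5.5.12, 6.5.1]{EG}. By \eqref{eq:H2}, the groups $H^2$ have constant dimension, so we may form the universal family of extensions \cite[\S5.4]{EG} $d-1$ times in succession, passing to an open subset each time. This gives an irreducible variety mapping to $\cX_{d,\red}$ whose image consists of all the nondegenerate representations of weight $\nu$. The closure of the image is irreducible and contains the component, so equals it.
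\end{proof}

\begin{lem}\label{lem:ord}
Let $\rbar$ be nondegenerate of weight $\nu$. Let $\ul$ be a Hodge type such that $\lambda_i=\nu_i+(p-1)\xi$ for all $i$, for some dominant $\xi$. Then the ordinary lifts of $\rbar$ of type $\ul$ are crystalline, and they are the points of a nonzero quotient of the universal lifting ring which is formally smooth over $\cO$.
\end{lem}

\begin{proof}
Consider lifts of $\rbar$ with a stable flag lifting $\Fil_\bullet$, such that inertia acts on the graded pieces as it does on crystalline characters of the prescribed weights. These inertial characters lift the $\chi_j|_{I_K}$, since $\prod_i\omega_i^{p-1}=1$. The functor is pro-represented by a ring $R$.

To see that $R$ is a quotient of the lifting ring, we show that the only such flag in the constant lift over $\F[x]/x^2$ is the constant one. Suppose its line is spanned by $v_1+xv$, with $v_1\in\Fil_1$ and $v\notin\Fil_1$. Then $\langle v_1,v\rangle$ is an extension of $\chi_1$ by itself with unramified class. It must be $\Fil_2$, contrary to nondegeneracy. So the line is constant, and we conclude by induction on $d$.

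Let $\mathfrak n$ be the module of endomorphisms strictly lowering the flag. Across a small extension of Artinian rings, first lift the flag and the diagonal characters. The remaining obstruction lies in $H^2(G_K,\mathfrak n)$. The module $\mathfrak n$ is filtered by the $\Hom(\chi_{j+1},\Fil_j)$, so \eqref{eq:H2} shows that the surjection
\[
H^2(G_K,\mathfrak n)\to\bigoplus_jH^2(G_K,\chi_j/\chi_{j+1})
\]
is an isomorphism. Changing the diagonal characters by unramified classes $\phi_j$ changes the $j$th component of the obstruction by the cup product of $\phi_j-\phi_{j+1}$ with the class of $\Fil_{j+1}/\Fil_{j-1}$. At Steinberg indices this class is tr\`es ramifi\'ee, so the obstruction can be removed. Hence $R$ is formally smooth.

Ordinary representations are semistable \cite[Lem.~3.1.4]{GG}. Consecutive Frobenius slopes differ by at least $1$, so nonzero monodromy would force two consecutive diagonal characters to have ratio $\varepsilon$. The Hodge--Tate weights exclude this at a Steinberg index, and the reduction excludes it at the other indices.
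\end{proof}

\section{Breuil--Kisin modules and their Sen operators}\label{sec:BK}

Let $C$ be the completion of $\overline K$. Embed $\gS=W(k)[[u]]$ in $\Ainf=W(\cO_C^\flat)$ by $u\mapsto[\pi^\flat]$; this map is flat. Fix $g\in I_K$ with $g(\pi^\flat)=\zeta\pi^\flat$, where $\zeta$ is a compatible system of primitive $p$-power roots of unity. Such a $g$ exists for every $p$, since $I_K$ is transitive on the $p$th roots of $\pi$. Put
\[
\mu=[\zeta]-1,\qquad\beta=u\mu/E(u).
\]
Then $\beta$ is a unit multiple of $u\varphi^{-1}(\mu)$. In $\cO_C^\flat$ we have $\mu=u^{e-1}\beta$, and $\beta^{p-1}/u^{p+e-1}$ is a unit, whose residue $\gamma$ lies in $k^\times$. Set $\theta_K=1$ if $e=1$, and $\theta_K=0$ otherwise.

\subsubsection*{Lattices in \'etale $\varphi$-modules}
Let $M=\bigoplus_iM_i$ be the \'etale $\varphi$-module of $\rbar$, normalised so that $M\otimes_{k((u))}C^\flat=\rbar\otimes_{\F_p}C^\flat$. Each $M_i$ is an $\F((u))$-vector space, and we identify $\varphi^*M_{i-1}$ with $M_i$. A \emph{lattice} $\gM$ in $M$ is a tuple of lattices $\gM_i\subset M_i$. Its \emph{type} is the tuple
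\[
a_i(\gM)=\inv(\varphi^*\gM_{i-1},\gM_i).
\]
In rank one, inertia acts on $\rbar$ by $\prod_i\omega_i^{a_i(\gM)}$.

We call $\gM$ \emph{ordinary} if each $a_i=a_i(\gM)$ has distinct entries, and $\rbar$ has a stable full flag for which $\gr_j\gM$ has type $(a_{i,j})_i$. Then $\varphi^*\gM_{i-1}$ has a basis $(b_j)$ \emph{adapted to the flag} such that $(u^{a_{i,j}}b_j)$ is a basis of $\gM_i$. Indeed $\gM_i\subset u^{a_{i,d}}\varphi^*\gM_{i-1}$, so a lift of a generator of $\gr_d\gM_i$ has the form $u^{a_{i,d}}b_d$; split it off and induct. The flag defined by $\gM_i$ on $\overline{\varphi^*\gM_{i-1}}=\overline{\gM_{i-1}}$ is the \emph{Hodge flag}. It is opposite to the flag coming from $\rbar$.

Let $\Lambda_i=\cO_C^\flat\otimes_{k,\iota_i}\F$, and fix an $\F$-algebra map $\Lambda_i\to\Fpbar$ factoring through $\overline k\otimes_{k,\iota_i}\F$. For $\alpha\in\{\beta,\mu\}$, call a lattice $L\subset M_i$ \emph{$\alpha$-stable} if $(g-1)L\subset\alpha L\otimes\Lambda_i$. Then $(g-1)/\alpha$ induces an endomorphism of $\overline L$, its \emph{residue}. Stability and residues pass to the lattices induced on subquotients of $\rbar$. Multiplying $L$ by $u^m$ preserves stability, and adds to the residue the scalar $m$ if $\alpha=\mu$, or $m\theta_K$ if $\alpha=\beta$.

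If every $\gM_i$ is $\beta$-stable, we call the residues $\Theta_i$ the \emph{Sen operators} of $\gM$. In that case $\varphi^*\gM_{i-1}$ is $\mu$-stable with residue $0$. So if $\gM$ is also ordinary, then $\Theta_i$ is triangular with diagonal $\theta_Ka_i$.

\begin{lem}\label{lem:stable}
If $L$ and $L'$ are $\alpha$-stable, then for every $m$ the span of the image of $L\cap u^mL'$ in $\overline L$ is stable under the residue of $L$.
\end{lem}

\begin{proof}
As $\Lambda_i$ is flat over $\F[[u]]$, the lattice $L\cap u^mL'$ is $\alpha$-stable.
\end{proof}

\subsubsection*{Crystals}
Let $\gS^{(\bullet)}$ be the \v Cech nerve of $(\gS,E)$ in the absolute prismatic site of $\cO_K$. Its terms are flat over $\gS$, and
\[
\gS^{(1)}=W(k)[[u,u']]\{X\}^\wedge,\qquad X=(u'-u)/E(u).
\]
The ideal $J=\ker(\gS^{(1)}\to\gS)$ is topologically generated by the $\delta^m(X)$. The ring $\gS^{(1)}/E$ is the completed divided power algebra in $X$ over $\cO_K$. Modulo $(p,u)$ the nerve becomes that of a group scheme with coordinate ring $k\langle X\rangle$ and group law $X+Y+\theta_KXY$. For these facts see \cite[\S3.5]{BL} and \cite{MW}.

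A representation $N$ of this group scheme is determined by the coefficient $\Theta$ of $X$ in its coaction, since the coefficient of $X^{[m]}$ is $\prod_{l<m}(\Theta-l\theta_K)$. Its cohomology is that of $\Theta:N\to N$, because $(1+\theta_KX)\,d/dX$ is surjective on $k\langle X\rangle$ with kernel $k$.

By a \emph{crystal} at $i$ we mean a finite $\F[[u]]$-module $N$ with a descent datum for $\gS^{(\bullet)}\otimes_{W(k),\iota_i}\F$. Write the descent datum as $x\mapsto x+\partial x$, with $\partial x\in N\otimes J$. Let $\Coc(N)\subset N\otimes J$ be the space of $1$-cocycles. Its elements $c$ correspond to extensions of crystals $N\oplus\F[[u]]v$ with $\partial v=c$. Each $u^mN$ is a subcrystal. If $N$ is free and $c\in\Coc(u^mN)$, its \emph{term of order $m$} is the coefficient of $X$ in $u^{-m}c$ modulo $u$, an element of $N/uN$. For $m=0$ we call this the \emph{constant term}.

Let $\ev:\gS^{(1)}\to\Ainf$ be the map of prisms with $u\mapsto u$ and $u'\mapsto g(u)$.

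\begin{lem}\label{lem:cocycles}
We have $\ev(J)\subset\beta\Ainf$. Let $N$ be a crystal.
\begin{enumerate}
\item If $uN=0$, the coefficient of $X$ gives a bijection $\Coc(N)\to N$. If $N$ is free, the term of order $m$ gives a bijection $\Coc(u^mN)/\Coc(u^{m+1}N)\to N/uN$.
\item If $N$ is free and $c\in\Coc(u^mN)$ has term $w$ of order $m$, then $\ev(c)/\beta u^m$ reduces to $w$ modulo the maximal ideal of $\cO_C^\flat$.
\item In the situation of \textup{(2)}, $\varphi(c)$ lies in $\Coc(u^{p(m+1)+e-1}\varphi^*N)$, and its term of that order is $\gamma w$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\ev(X)=\beta$. The ideal $(\varphi^{-1}(\mu))$ is stable under $\delta$, and $\delta(u^lx)=u^{pl}\delta(x)$. So $\ev(\delta^mX)\in u^{p^m-1}\beta\Ainf$, which proves the first claim.

The first part of (1) follows from the description of representations above. Since $H^2$ vanishes for crystals killed by $u$, the functor $\Coc$ is exact on crystals of finite length. The second part follows on passing to the limit.

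For (2), it remains to see that the coefficient of $X$ in $\delta^m(X)$ modulo $E$ is zero when $m\ge1$. Now $p^m\delta^m(X)\equiv\varphi^m(X)$ modulo $J^2$, and $\varphi^m(X)=(u'^{p^m}-u^{p^m})/\varphi^m(E)$ vanishes modulo $E$.

By (1) and (2), the order and the leading term of a cocycle can be read off from its image under $\ev$. So (3) follows from $\ev(\varphi c)=\varphi(\ev c)$ and the definition of $\gamma$.
\end{proof}

An \emph{$F$-crystal} is a tuple of free crystals $\gM_i$ with isomorphisms $\varphi^*\gM_{i-1}[1/u]\cong\gM_i[1/u]$ respecting the descent data. Its \'etale realisation \cite[\S3]{BS} is a representation $\rbar$, and $\gM$ is a lattice in the \'etale $\varphi$-module of $\rbar$. We have $(g-1)x=\ev(\partial x)$. So $\gM$ is $\beta$-stable, and $\Theta_i\overline x$ is the constant term of $\partial x$.

\subsubsection*{Crystalline representations}
Let $r:G_K\to\GL_d(\cO)$ be crystalline of type $\ul$. Its Breuil--Kisin module \cite{Kis} is a tuple of free $\cO[[u]]$-modules $\gM(r)_i$. The Frobenius matrix $\Phi_i$ is invertible away from the primes $u-\kappa(\pi)$ with $\kappa\mid i$, where its elementary divisors have exponents $-(\lambda_\kappa+\eta)$. The $\varphi$-module $(\gM(r)/u)[1/p]$ is $D_{\mathrm{cris}}(r)$. By \cite[Thm.~5.6, \S7]{BS}, $\gM(r)$ functorially carries a descent datum over $\gS^{(1)}$. Hence $(g-1)\gM(r)\subset\beta\,\gM(r)\otimes\Ainf$, and $\Mbar(r)=\gM(r)/\varpi$ is an $F$-crystal.

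\begin{lem}\label{lem:type}
We have $a_i(\Mbar(r))\le\lambda_i+e\eta$. Moreover $r$ is ordinary if and only if $\rbar$ has a stable flag for which $\gr_j\Mbar(r)$ has type $((\lambda_i+e\eta)_j)_i$ for all $j$. In that case $\Mbar(r)$ is ordinary of type $\lambda+e\eta$, with a flag of subcrystals.
\end{lem}

\begin{proof}
For $1\le j\le d$ put
\[
\Psi_i=\prod_{\kappa\mid i}(u-\kappa(\pi))^{\sum_{l\le j}(\lambda_\kappa+\eta)_l}\cdot\wedge^j\Phi_i .
\]
This matrix has entries in $\cO[[u]]$, and is a unit for $j=d$. Reducing modulo $\varpi$ gives the inequality.

Suppose there is a flag as stated. Modulo $(\varpi,u)$, each $\Psi_i$ carries the line $\wedge^j\Fil_j$ isomorphically to the next such line. So the product of the $\Psi_i(0)$ has a unit eigenvalue. Thus $D_{\mathrm{cris}}(r)$ has a $\varphi$-stable submodule of rank $j$ whose Newton number is the least possible Hodge number. By weak admissibility it comes from a subrepresentation with the $j$ lowest weights at every $\kappa$. These submodules are the steps of the slope filtration, so they are nested, and $r$ is ordinary.

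Conversely let $r$ be ordinary, and let $x_i\in\wedge^j\gM(r)_i$ be the image of a generator of $\wedge^j\gM(\Fil_jr)_i$. It is nonzero modulo $\varpi$, and $\Psi_i\varphi(x_{i-1})$ is a unit multiple of $x_i$. The $u$-adic valuations modulo $\varpi$ therefore satisfy $v(x_i)\ge p\,v(x_{i-1})$ for all $i$, so they vanish. Hence $\gM(\Fil_jr)$ is a direct summand, and the graded pieces of $\Mbar(r)$ have the stated types. In particular $\lambda_i+e\eta\in\Wt(a_i(\Mbar(r)))$, so the inequality is an equality.
\end{proof}

For $e=1$ the eigenvalues of the Sen operator record the Hodge--Tate weights modulo $p$; compare \cite{BL,GL}. For $e>1$ they do not, and we use an auxiliary lattice.

\begin{lem}\label{lem:log}
Suppose $\ul$ is concentrated. For each $i$ there is a $\mu$-stable lattice $Q\subset M_i$ such that $\inv(Q,\Mbar(r)_i)\le(e-1)\eta$, and such that the eigenvalues of its residue are the entries of $\lambda_i+\eta$.
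\end{lem}

\begin{proof}
Choose $\kappa\mid i$ with $\lambda_\kappa=\lambda_i$ and all other $\lambda_{\kappa'}$, $\kappa'\mid i$, zero. Write $E=PP'$ in $\cO[[u]]$, with $P=u-\kappa(\pi)$. Put $\gP=\varphi^*\gM(r)_{i-1}$ and
\[
\gQ=\gM(r)_i[1/P']\cap\gP[1/P].
\]
This module is reflexive, hence free, over $\cO[[u]]$. It agrees with $\gM(r)_i$ after inverting $P'$, and with $\gP$ after inverting $P$. Let $Q=\gQ/\varpi$. The bound on $\inv(Q,\Mbar(r)_i)$ follows by taking minors, as in Lemma~\ref{lem:type}.

Let $A=\Ainf\otimes_{W(k),\iota_i}\cO$ and $\beta_0=u\mu/P\in A$. We have $(g-1)\cO[[u]]\subset u\mu A$ and $(g-1)\gP\subset u\mu\,\gP\otimes A$. Also $g(P)/P$ and $g(P')/P'$ are units. Hence the matrix $B$ of $(g-1)/\beta_0$ on a basis of $\gQ$ has entries in $A[1/P']$ and in $A[1/P]$. By flatness the intersection of these rings is $A$. As $\beta_0\equiv\mu$ modulo $\varpi$, the lattice $Q$ is $\mu$-stable.

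Since $\cO[[u]][1/p]$ is a principal ideal domain, $\gP[1/p]$ has a basis $(b_j)$ such that $(P^{h_j}b_j)$ is a basis of $\gQ[1/p]$, where $h=\lambda_i+\eta$. Because $u\mu=P\beta_0$, passing to this basis only conjugates $B$ modulo $P$. For the same reason the new matrix is triangular modulo $P$, with diagonal entries $((1+\beta_0)^{h_j}-1)/\beta_0$. The ring $A/P$ is $p$-torsion free, so this determines the characteristic polynomial of $B$ over $A/P$. Its image over $\Fpbar$ has roots $h_j$.
\end{proof}

\section{Transverse lattices}\label{sec:transverse}

\begin{defn}
A lattice $\gM$ is \emph{transverse} if it is ordinary and $\beta$-stable, and each $\Theta_i$ is transverse to the Hodge flag of $\overline{\gM_i}$.
\end{defn}

\begin{prop}\label{prop:inequality}
Let $\gM$ be a transverse lattice and $\gM'$ a $\beta$-stable lattice for the same $\rbar$. Put $\xi_i=\inv(\gM_i',\gM_i)$. Then for all $i$,
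\[
a_i(\gM)+p\,\xi_{i-1}\le a_i(\gM')+\xi_i .
\]
If $a_i(\gM')\le a_i(\gM)$ for all $i$, then $\gM'=\gM$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:stable}, the subspaces of $\overline{\gM_{i-1}}$ cut out by the $u^m\gM'_{i-1}$ are $\Theta_{i-1}$-stable, so they are transverse to the Hodge flag. The $u^m\varphi^*\gM'_{i-1}$ cut out the same subspaces of $\overline{\varphi^*\gM_{i-1}}$. Lemma~\ref{lem:straight} therefore gives
\[
\inv(\varphi^*\gM'_{i-1},\gM_i)=p\,\xi_{i-1}+a_i(\gM).
\]
The triangle inequality through $\gM_i'$ bounds the left side by $a_i(\gM')+\xi_i$.

Under the last hypothesis, $p\,\xi_{i-1}\le\xi_i$ for all $i$. Applying $\|\cdot\|$ shows that the $\xi_i$ are central, and comparing sums of entries shows that they vanish.
\end{proof}

\begin{prop}\label{prop:linkage}
Let $\rbar$ be nondegenerate of weight $\nu$, with a transverse lattice $\gM$ of type $\nu+e\eta$. Let $r$ be a crystalline lift of type $\ul$, and put $\xi_i=\inv(\Mbar(r)_i,\gM_i)$. Then for all $i$,
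\begin{equation}\label{eq:ineq}
\nu_i+p\,\xi_{i-1}\le\lambda_i+\xi_i .
\end{equation}
If $\ul$ is concentrated, then also
\begin{equation}\label{eq:link}
\nu_i+\eta\sim\lambda_i+\eta+m_i\quad\text{for some }m_i\in\Wt(\xi_i).
\end{equation}
\end{prop}

\begin{proof}
Lemma~\ref{lem:type} and Proposition~\ref{prop:inequality} give \eqref{eq:ineq}.

By Lemma~\ref{lem:ord}, $\rbar$ has a crystalline lift $r_0$ whose Hodge type is concentrated with sums $\nu_i$. By Proposition~\ref{prop:inequality}, $\Mbar(r_0)=\gM$. Fix $i$, and let $Q$ and $Q_0$ be the lattices that Lemma~\ref{lem:log} attaches to $r$ and $r_0$. We claim that $\inv(Q,Q_0)\le\xi_i$. If $e=1$, then $Q=\Mbar(r)_i$ and $Q_0=\gM_i$, and this is clear.

Let $e>1$ and $h=\inv(Q_0,\gM_i)$. Choose a basis $(x_j)$ of $\gM_i$ such that the $x_j'=u^{-h_j}x_j$ form a basis of $Q_0$. Then $(g-1)x_l\in\beta u^{e-1+h_l}Q_0\otimes\Lambda_i$, so
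\[
\Theta_i\overline x_l\in\langle\overline x_j: h_j\ge h_l+e-1\rangle .
\]
Thus $\Theta_i$ is strictly upper triangular in this basis. It has rank $d-1$ by Lemma~\ref{lem:linear}(3), so its entries just above the diagonal are nonzero. Hence $h_j-h_{j+1}\ge e-1$ for all $j$. Together with $h\le(e-1)\eta$, this forces $h=(e-1)\eta$.

For $j<l$, compare the $(j,l)$ entry of $(g-1)/\mu$ on the $x'_j$ with that of $(g-1)/\beta$ on the $x_j$. Up to a unit, the first is $u^{(e-1)(l-j-1)}$ times the second. So the residue of $Q_0$ satisfies the hypothesis of Lemma~\ref{lem:linear}(2) for the flag defined by $\gM_i$, and is transverse to it. By Lemmas~\ref{lem:stable} and~\ref{lem:straight},
\[
\inv(Q,Q_0)+(e-1)\eta=\inv(Q,\gM_i)\le\inv(Q,\Mbar(r)_i)+\xi_i\le(e-1)\eta+\xi_i .
\]
This proves the claim.

It follows that $\gr_jQ_0=u^{m_j}\gr_jQ$ for some $m\in\Wt(\xi_i)$. The residues on these graded pieces differ by $m_j$. Since $\Wt(\xi_i)$ is stable under permutations, Lemma~\ref{lem:log} gives \eqref{eq:link}.
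\end{proof}

\section{Existence of transverse lattices}\label{sec:existence}

\begin{thm}\label{thm:existence}
For every restricted $\nu$ there is a nondegenerate representation of weight $\nu$ with a transverse lattice of type $\nu+e\eta$.
\end{thm}

The proof occupies this section. For $n=1,\dots,d$ we construct an ordinary $F$-crystal $\gN$ of rank $n$. Its type will consist of the first $n$ entries of the $\nu_i+e\eta$, its representation will be nondegenerate, and it will satisfy the following condition for each $i$.

\begin{itemize}
\item[$(*)$] Write $\Theta_i$ in a basis splitting the stable flag and the Hodge flag. Enlarge it to a $d\times d$ matrix whose $j$th column, for $j>n$, has $\theta_K(\nu_i+e\eta)_j$ on the diagonal, $1$ just above it, and $0$ elsewhere. Then this matrix is transverse to the standard descending flag.
\end{itemize}

Rescaling the basis does not affect $(*)$. By Lemma~\ref{lem:linear}(4), $(*)$ implies that $\gN$ is transverse. If $e>1$ the matrix is strictly upper triangular, and $(*)$ says exactly that $\Theta_i$ has rank $n-1$. For $n=1$ we take the reduction of the module of a crystalline character, and $(*)$ holds by Lemma~\ref{lem:linear}(2).

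\subsubsection*{The extension problem}
Suppose $\gN$ has been constructed in rank $n<d$. Twisting by a rank one $F$-crystal changes the $\Theta_i$ by scalars, so we may assume that the next graded piece is to have type $0$. Put $\gP_i=\varphi^*\gN_{i-1}$. Then $\gN_i\subset u\gP_i$.

Suppose given $s_i\in\F^\times$, $c_i\in\Coc(\gN_i)$ and $y_i\in\gP_i$ with
\begin{equation}\label{eq:ext}
c_i=s_i\,\varphi(c_{i-1})+\partial y_i .
\end{equation}
They define an ordinary $F$-crystal of the required type, namely
\[
\gM_i=\gN_i\oplus\F[[u]]v_i,\qquad\partial v_i=c_i,\qquad v_i=s_i\varphi(v_{i-1})+y_i .
\]
Its quotient character is unramified, and determines and is determined by $s=\prod_is_i$. We have $\Theta_i\overline v_i=w_i$, where $w_i$ is the constant term of $c_i$. If all $y_i$ lie in $u\gP_i$, then $\overline v_i$ spans the line of the Hodge flag, so $w_i$ is the new column in $(*)$.

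Fix $i$ for the moment. Let $(b_j)$ be an adapted basis of $\gP_i$ such that the $u^{a_j}b_j$ form a basis of $\gN_i$. Put $t_j=a_j-e+1$, so that
\[
t_1>\dots>t_n=\nu_{i,n}-\nu_{i,n+1}+1,\qquad1\le t_n\le p .
\]
Identify $\gP_i/u$ with $\gN_{i-1}/u$, and set $U_{i-1}=\langle\overline b_j:t_j\le p\rangle$. This space contains $\overline b_n$.

Suppose that $\Theta_i$ is not invertible on $\gN_i/u$. Let $j(i)$ be the last index at which its diagonal entry vanishes. Thus $j(i)=n$ if $e>1$, while for $e=1$ it is the largest $j$ with $p\mid t_j$. By Lemma~\ref{lem:linear}(3), $\im\Theta_i$ is the kernel of a linear form $\ell_i$ which is nonzero on the line of the Hodge flag. Now $\Theta_i$ is invertible modulo $\Fil_{j(i)}$ but not modulo $\Fil_{j(i)-1}$. So $\ell_i$ vanishes on $\Fil_{j(i)-1}$, and we may normalise it by $\ell_i(u^{a_{j(i)}}b_{j(i)})=1$.

Call $i$ \emph{resonant} if $\Theta_i$ is not invertible and $t_{j(i)}=p$. In that case let $\ell_i'$ be the $\overline b_{j(i)}$-coordinate on $U_{i-1}$.

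\begin{lem}\label{lem:step}
Let $c\in\Coc(\gN_{i-1})$ have constant term $w\in U_{i-1}$, and let $w'\in\gN_i/u$. If $i$ is resonant, assume that $\ell_i(w')=\gamma\,\ell_i'(w)$. Then there is $y\in\gP_i$ such that $\varphi(c)+\partial y$ lies in $\Coc(\gN_i)$ and has constant term $w'$. If $e=1$, we can take $y\in u\gP_i$.
\end{lem}

\begin{proof}
Say that a cocycle has \emph{level $t$ and leading term $z$} if it lies in $\Coc(u^{t+e-1}\gP_i)$ and its term of that order is $z$ (possibly zero). Let $x\in\gN_{i-1}$. From $u'=u+u^eX$ and Lemma~\ref{lem:cocycles}(3) we obtain:
\begin{enumerate}
\item[(a)] for $t\ge1$ prime to $p$, the coboundary $\partial(u^t\varphi(x))$ has level $t$ and leading term $t\overline x$;
\item[(b)] for $m\ge1$, the coboundary $\partial\varphi(u^{m-1}x)$ has level $pm$ and leading term $\gamma(\Theta_{i-1}+(m-1)\theta_K)\overline x$;
\item[(c)] $\varphi(c)$ has level $p$ and leading term $\gamma w$.
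\end{enumerate}
The elements to which $\partial$ is applied here lie in $u\gP_i$, except at level $p$.

Put $N_t=\gN_i+u^{t+e-1}\gP_i$. Then
\[
N_t/N_{t+1}\cong(\gP_i/u)/\langle\overline b_j:t_j\le t\rangle .
\]
For every $t\ge1$, the leading terms in (a) or (b) fill out this quotient. In case (b) this holds by Lemma~\ref{lem:linear}(3), because $t_n\le p$. Also $N_t=\gN_i$ for large $t$. By Lemma~\ref{lem:cocycles}(1), any element of $\Coc(N_t)$ can therefore be moved into $\Coc(\gN_i)$ by adding coboundaries (a) and (b) of levels at least $t$.

As $w\in U_{i-1}$, we have $\varphi(c)\in\Coc(N_{p+1})$. So adding coboundaries of levels greater than $p$ gives some $c'\in\Coc(\gN_i)$. Adding elements of $\partial\gN_i$ changes its constant term by an arbitrary element of $\im\Theta_i$. This finishes the proof if $\Theta_i$ is invertible.

Otherwise put $j=j(i)$. It remains to arrange the value of $\ell_i$. Suppose an element of $\Coc(\gN_i)$ has level $t_j$. Its constant term has no component along $u^{a_l}b_l$ for $l>j$. So the value of $\ell_i$ on the constant term is the $\overline b_j$-coordinate of the leading term. If $i$ is resonant, this applies to $c'$ and gives $\gamma\,\ell_i'(w)$, as required.

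Suppose $i$ is not resonant. If $e>1$, then $j=n$ and $t_n<p$, and (a) gives a coboundary of level $t_j$ with leading term $\overline b_j$. If $e=1$, then $t_j\ge2p$ and $j<n$, and (b) gives one with leading term in $\overline b_j+\F\overline b_n$. In both cases it lies in $\Coc(N_{t_j+1})$. Correcting it at higher levels gives a coboundary in $\Coc(\gN_i)$ on whose constant term $\ell_i$ is $1$. We add a suitable multiple of it to $c'$. When $e=1$, no coboundary of level $p$ has been used.
\end{proof}

\begin{lem}\label{lem:fixed}
There is a finite set $\Sigma\subset\Fpbar^\times$, depending only on $\gN$, with the following property. Let $w_i\in U_i$ and $s_i\in\F^\times$ satisfy $\prod_is_i\notin\Sigma$ and
\begin{equation}\label{eq:res}
\ell_i(w_i)=\gamma s_i\,\ell_i'(w_{i-1})\quad\text{for all resonant }i .
\end{equation}
Then \eqref{eq:ext} has a solution with constant terms $w_i$, and with $y_i\in u\gP_i$ if $e=1$. If $n=1$ is a Steinberg index, we can take $\Sigma$ empty.
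\end{lem}

\begin{proof}
For $m_0$ large, $\varphi$ maps $\Coc(u^m\gN_{i-1})$ into $\Coc(u^{m+1}\gN_i)$ for all $m\ge m_0$ and all $i$. The subspace $\Coc(u^{m_0}\gN_{i-1})$ has finite codimension in $\Coc(u\gN_{i-1})$. Apply Lemma~\ref{lem:step}, with $w=w'=0$, to a basis of a complement. This gives linear maps
\[
T_i:\Coc(u\gN_{i-1})\to\Coc(u\gN_i),\qquad T_i(c)=\varphi(c)+\partial y_i(c),
\]
with $y_i(c)=0$ on the subspace. Their composite $T$ around $\Z/f\Z$ is $u$-adically contracting on a stable subspace of finite codimension. So $1-sT$ is bijective for all $s$ outside a finite set $\Sigma$. If $n=1$ is a Steinberg index, then $\varphi$ maps $\Coc(u^m\gN_{i-1})$ into $\Coc(u^{pm}\gN_i)$, so we may take $m_0=1$ and $\Sigma=\varnothing$.

By Lemma~\ref{lem:cocycles}(1) there are cocycles $c_i'$ with constant terms $w_i$. By Lemma~\ref{lem:step} there are $y_i'$ such that
\[
z_i=s_i\varphi(c'_{i-1})+\partial y_i'-c_i'\in\Coc(u\gN_i).
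\]
Solve $c_i''-s_iT_i(c''_{i-1})=z_i$ with $c_i''\in\Coc(u\gN_i)$. Then $c_i=c_i'+c_i''$ and $y_i=y_i'+s_iy_i(c''_{i-1})$ satisfy \eqref{eq:ext}.
\end{proof}

\subsubsection*{The inductive step when $n$ is not a Steinberg index}
Consider the tuples $(w_i)\in\prod_iU_i$ such that $(*)$ holds with new column $w_i$, and such that both $\ell_i(w_i)$ and $\ell_i'(w_{i-1})$ are nonzero for resonant $i$. The first condition is open by Lemma~\ref{lem:linear}(1). By $(*)$ for $\gN$, it holds when each $w_i$ spans the line of the Hodge flag of $\gN$. So these tuples form a dense open set.

For resonant $i$ define $s_i$ by \eqref{eq:res}, and choose the other $s_i$ freely. We claim that $s=\prod_is_i$ takes infinitely many values. This is clear if some $i$ is not resonant. If all are resonant, then $j(i)\ne n$ for some $i$, because $n$ is not a Steinberg index. The dependence of $s$ on $w_{i-1}$ is through the factor $\ell_{i-1}(w_{i-1})/\ell_i'(w_{i-1})$. This is nonconstant, since at $\overline b_n$ the denominator vanishes and the numerator does not.

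We can thus arrange that $s\notin\Sigma$ and $\chi_n/\chi_{n+1}\ne1,\ebar$. Lemma~\ref{lem:fixed} gives an extension $\gM$ satisfying $(*)$. Here we use $y_i\in u\gP_i$ if $e=1$, and the rank criterion for $(*)$ if $e>1$.

The rank two quotient $\gM/\Fil_{n-1}$ is transverse by Lemma~\ref{lem:linear}(4). If its representation were split, the direct sum of its graded pieces would be a $\beta$-stable lattice of the same type. By Proposition~\ref{prop:inequality} the two lattices would coincide. But in the direct sum the Hodge line is stable under the Sen operator, a contradiction. So the representation of $\gM$ is nondegenerate.

\subsubsection*{The inductive step when $n$ is a Steinberg index}
Now the character $\chi_{n+1}=\chi_n\ebar^{-1}$ is prescribed, and we argue differently. Let $\rbar_n$ be the representation of $\gN$, and put $V=\rbar_n\otimes\chi_{n+1}^{-1}$.

The image of $H^1(G_K,V)\to H^1(G_K,\ebar)$ contains a tr\`es ramifi\'ee class. Otherwise, by duality, the unramified line would die in $H^1(G_K,V^\vee(1))$. Then $\rbar_n$ would have as a quotient a self-extension of $\chi_n$ with unramified class, contrary to nondegeneracy. So $\rbar_n$ extends to a nondegenerate representation of dimension $n+1$.

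By Lemmas~\ref{lem:ord} and~\ref{lem:type}, this representation comes from an ordinary $F$-crystal $\gM$ of the required type. By Proposition~\ref{prop:inequality}, $\Fil_n\gM$ equals $\gN$ as a lattice. It therefore has the same Sen operators and Hodge flags, and we may take it as $\gN$. After twisting by the inverse of $\gr_{n+1}\gM$, we can describe $\gM$ by a solution of \eqref{eq:ext} with all $s_i=1$. Changing the $v_i$ by elements of $\gN_i$, we may assume that $y_i\in u\gP_i$.

All $t_j$ are at least $p$. So $c_i$ and $\varphi(c_{i-1})$ have level $p$, and hence so does $\partial y_i$. By (a) this forces $y_i\in u^p\gP_i$, and then $\partial y_i$ has level $p+1$ by (a) and (b). Comparing leading terms at level $p$ shows that $w_{i-1}\in\F\overline b_n$ and that \eqref{eq:res} holds. Thus either all the $w_i$ vanish or none does. In the second case $(*)$ for $\gM$ is just $(*)$ for $\gN$.

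To exclude the first case, pass to $\gM/\Fil_{n-1}$, so that $n=1$. An extension with nonzero $w_i$ is then transverse, whatever the $s_i$. By Proposition~\ref{prop:inequality} and Lemma~\ref{lem:type}, its representation has no crystalline lift with all $\lambda_\kappa$ central. The ratio of its two characters is an unramified twist of $\ebar$. If the ratio were not $\ebar$, such a lift would exist because $H^2$ vanishes. If the ratio were $\ebar$ and the class were not tr\`es ramifi\'ee, one would exist by Kummer theory of units. So the ratio is $\ebar$ and the class is tr\`es ramifi\'ee.

By Lemma~\ref{lem:fixed}, an extension with nonzero $w_i$ does exist for some $s_i$. Its ratio of characters is $\ebar$, so $\prod_is_i=1$, and after rescaling the $v_i$ we may take all $s_i=1$. The solutions of \eqref{eq:ext} with $s_i=1$ form a vector space. It carries two linear forms: the constant term $w_0$, and the pairing of the extension class with a nonzero unramified class. We have shown that the first is nonzero and vanishes on the kernel of the second. So they have the same kernel. As the class of $\gM$ is tr\`es ramifi\'ee, its $w_i$ are nonzero. This completes the proof of Theorem~\ref{thm:existence}.\qed

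\section{The cycles on the stacks \texorpdfstring{$\cX_{d,\red}$}{X(d,red)}}\label{sec:cycles}

\begin{thm}\label{thm:support}
Let $\ul$ be any Hodge type, and suppose that $\cX^{F(\nu)}_{d,\red}$ occurs in $Z(\ul)$. Then there are dominant $\xi_i$ such that $\nu_i+p\,\xi_{i-1}\le\lambda_i+\xi_i$ for all $i$. If $\ul$ is concentrated, they can be chosen so that \eqref{eq:link} also holds.
\end{thm}

\begin{proof}
Take $\rbar$ as in Theorem~\ref{thm:existence}. By Lemma~\ref{lem:dense} it lies on the component, so it has a crystalline lift of type $\ul$. Apply Proposition~\ref{prop:linkage}.
\end{proof}

\begin{lem}\label{lem:multone}
In the situation of Lemma~\ref{lem:ord}, suppose that every crystalline lift of $\rbar$ of type $\ul$ is ordinary. Then $\cX^{F(\nu)}_{d,\red}$ occurs in $Z(\ul)$ with multiplicity one.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:ord}, every nondegenerate representation of weight $\nu$ has a crystalline lift of type $\ul$. So by Lemma~\ref{lem:dense} the component occurs, and it contains $\rbar$. The ring $R^{\ul}_{\rbar}$ equals the formally smooth ring of Lemma~\ref{lem:ord}, since both are reduced and flat with the same $\Qpbar$-points. So the special fibre is smooth at $\rbar$, and the multiplicity is one.
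\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangular}]
Suppose that $\cX^{F(\nu)}_{d,\red}$ occurs. Apply $\|\cdot\|$ to the inequalities of Theorem~\ref{thm:support} and sum over $i$. This gives
\[
\|F(\nu)\|+(p-1)\sum_i\|\xi_i\|\le\|\sigma\| .
\]
If $\|F(\nu)\|=\|\sigma\|$, then the $\xi_i$ are central and $\lambda_i=\nu_i+p\,\xi_{i-1}-\xi_i$. Hence $F(\nu)=\sigma$.

Now take $\nu=\lambda$, and let $\rbar$ and $\gM$ be as in Theorem~\ref{thm:existence}. Any crystalline lift $r$ of type $\ul$ has $\Mbar(r)=\gM$, by Lemma~\ref{lem:type} and Proposition~\ref{prop:inequality}. So $r$ is ordinary by Lemma~\ref{lem:type}, and Lemma~\ref{lem:multone} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
In both cases $\wid(\lambda_i)\le p-1$, and each $\lambda_i$ is minimal among the dominant weights linked to it. Suppose that $\cX^{F(\nu)}_{d,\red}$ occurs. Take $\rbar$ and $\gM$ as in Theorem~\ref{thm:existence}, let $r$ be any crystalline lift of type $\ul$, and define $\xi_i$ as in Proposition~\ref{prop:linkage}. Multiplying the $\gM_i$ by powers of $u$ replaces $\nu$ by an equivalent tuple, and lets us assume that $\xi_{i,d}=0$ for all $i$.

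If all $\xi_i=0$, then $\nu_i\le\lambda_i$ and the two are linked, so $\nu=\lambda$. Otherwise choose $i$ with $\wid(\xi_{i-1})$ maximal. From
\[
\wid(\nu_i)+p\wid(\xi_{i-1})\le\wid(\lambda_i)+\wid(\xi_i)
\]
we get $\wid(\xi_{i-1})=\wid(\xi_i)=1$, $\wid(\lambda_i)=p-1$ and $\wid(\nu_i)=0$. By induction this holds for all $i$. That is impossible for small $\sigma$, so (1) follows from Theorem~\ref{thm:triangular}.

In case (2), the remaining possibility is $\xi_i=(1,0)$ and $\nu_i=\lambda_i-(p-1,0)$, so that $F(\nu)=\chi$. This component does occur, by Lemmas~\ref{lem:dense} and~\ref{lem:ord}. After twisting assume $\nu=0$. The lattice $\Mbar(r)_i$ contains $\gM_i$ with colength one. We claim that it is obtained by enlarging $\gr_1$.

If $e>1$, the image of $u\Mbar(r)_i$ in $\overline{\gM_i}$ is a $\Theta_i$-stable line by Lemma~\ref{lem:stable}, and $\Fil_1$ is the only one. If $e=1$, then $\Theta_i$ acts on $\gr_1\gM_i$ by $0$, whereas both eigenvalues on $\Mbar(r)_i$ are $-1$ by Lemma~\ref{lem:log}; so $\gr_1$ must change. This proves the claim.

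The graded pieces of $\Mbar(r)$ therefore have types $e\eta+(p-1,0)=\lambda_i+e\eta$. So $r$ is ordinary by Lemma~\ref{lem:type}, and Lemma~\ref{lem:multone} completes the proof of (2).

The cycle does not depend on the lift $\ul$ of $\sigma$, which gives the statement about $W(\rbar)$. Its multiplicities are at most one, so the special fibre is generically reduced. This property passes to versal rings, by \cite[Lem.~4.5]{CEGS} and the proof of \cite[Thm.~4.6]{CEGS}; those arguments do not involve $p$ or $d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:basis}]
Let $\ul$ lift $\sigma$. Then $\overline V_{\ul}$ has the same composition factors as the tensor product of the Weyl modules of highest weights $\lambda_i$. Removing a Frobenius twist does not raise the height. So Steinberg's tensor product theorem \cite[II.3.17]{Jan} shows that $\sigma$ occurs once and that all other factors have smaller height.

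Hence the chosen equations \eqref{eq:BM} form a unitriangular system, and have a unique solution. By Theorem~\ref{thm:triangular} and induction on the height, $Z^\sigma-\cX^\sigma_{d,\red}$ involves only smaller heights. Thus $\sigma\mapsto Z^\sigma$ is an isomorphism. If $\sigma$ is small, the Weyl modules are irreducible by the linkage principle \cite[II.6.13]{Jan}, so $Z^\sigma=Z(\ul)=\cX^\sigma_{d,\red}$.
\end{proof}

For $d=2$ all restricted Weyl modules are irreducible. So $Z^\sigma=Z(\ul)$ for every $\sigma$, and by Theorem~\ref{thm:small} these cycles are given, for every $p$, by the formulas of Theorem~\ref{thm:CEGS}.

\appendix

\section{Two lemmas on flags and lattices}

\begin{lem}\label{lem:linear}
Let $V=H^1\supset\dots\supset H^d\supset H^{d+1}=0$ be a full flag of a vector space over $\Fpbar$, and let $\Theta$ be an endomorphism of $V$.
\begin{enumerate}
\item Being transverse to $H^\bullet$ is an open condition on $\Theta$.
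\item Suppose that for $2\le j\le d$ we have $\Theta H^j\subset H^{j-1}$, and that the induced map $H^j/H^{j+1}\to H^{j-1}/H^j$ is nonzero. Then $\Theta$ is transverse.
\item If $\Theta$ is transverse, then $\im(\Theta-a)+H^d=V$ for every scalar $a$.
\item If $\Theta$ is transverse and $W'\subset W''$ are stable, then $\Theta$ is transverse to the induced flag on $W''/W'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pairs $(\Theta,W)$ violating the condition form a closed set, and Grassmannians are proper.

(2) If $0\ne w\in H^{j+1}$, then $w,\Theta w,\dots,\Theta^jw$ are linearly independent. So $w$ lies in no stable subspace of dimension $j$.

(3) A hyperplane containing $\im(\Theta-a)$ is stable, so it does not contain $H^d$.

(4) Let $W$ be stable of dimension $j$, with $W'\subset W\subset W''$. Then
\[
W\cap\bigl(W'+(W''\cap H^{j+1})\bigr)=W'+(W\cap H^{j+1})=W'.\qedhere
\]
\end{proof}

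\begin{lem}\label{lem:straight}
Let $L',L,L''$ be lattices such that $\inv(L,L'')$ has distinct entries, and let $H^\bullet$ be the flag of $\overline L$ defined by $L''$. Suppose that for every $m$, the span $W$ of the image of $L\cap u^mL'$ in $\overline L$ meets $H^{\dim W+1}$ trivially. Then
\[
\inv(L',L'')=\inv(L',L)+\inv(L,L'').
\]
\end{lem}

\begin{proof}
Put $\xi=\inv(L',L)$ and $a=\inv(L,L'')$. Choose bases $(x_j)$ and $(b_j)$ of $L$ such that $(u^{-\xi_j}x_j)$ is a basis of $L'$ and $(u^{a_j}b_j)$ is a basis of $L''$. Put $A_j=\langle x_1,\dots,x_j\rangle$ and $B^j=\langle b_j,\dots,b_d\rangle$. Call $j$ a break if $j\in\{0,d\}$ or $\xi_j>\xi_{j+1}$. Then $L'$ is the sum of the $u^{-\xi_j}A_j$ over the positive breaks, and $L''=\sum_ju^{a_j}B^j$.

By hypothesis $L=A_j\oplus B^{j+1}$ at each break. So for consecutive breaks $j<j'$, the module $A_{j'}\cap B^{j+1}$ maps isomorphically onto $B^{j+1}/B^{j'+1}$. Replace $b_{j+1},\dots,b_{j'}$ by the corresponding elements of $A_{j'}\cap B^{j+1}$. This leaves every $B^l$ unchanged, and now $A_j=\langle b_1,\dots,b_j\rangle$ at each break. Hence $(u^{-\xi_j}b_j)$ is a basis of $L'$ and $(u^{a_j}b_j)$ is a basis of $L''$.
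\end{proof}

\end{document}
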